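\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs}
\usepackage{mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmAlph}{Theorem}
\renewcommand{\thethmAlph}{\Alph{thmAlph}}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathscr{O}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\GL}{GL}
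\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\Sp}{Sp}

\title[The Diagonal of a Cubic]{The Diagonal of a Cubic Hypersurface over a Finite Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension \(n\ge3\), most smooth cubic hypersurfaces over a large finite field of odd characteristic admit an integral decomposition of the diagonal. The proportion of possible exceptions decreases doubly exponentially with \(n\). The decomposition is forced by the parity of the numbers of points, through a trace formula for zero-cycles.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Let \(V\) be a vector space of dimension \(n+2\) over a field \(k\), and let \(X\subset\PP(V)\) be a smooth cubic hypersurface with a rational point \(o\). For a field extension \(L/k\), denote by \(A_0(X_L)\subset\CH_0(X_L)\) the group of zero-cycle classes of degree zero. One says that \(X\) admits a \emph{decomposition of the diagonal} if
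\[
\Delta_X=X\times o+Z\qquad\text{in }\CH_n(X\times X),
\]
where \(Z\) is supported on \(D\times X\) for a proper closed subset \(D\subset X\). By \cite[Section~1]{ACTP}, this is equivalent to the universal triviality of \(\CH_0\), that is, to
\[
A_0(X_L)=0\qquad\text{for every field extension }L/k.
\]
Stably rational varieties have this property, and it makes all unramified cohomology constant \cite{Merkurjev}. Deciding which cubics have it is a central part of the rationality problem.

Over \(\CC\), Voisin \cite{Voisin} proved that a decomposition exists for special cubic fourfolds of discriminant not divisible by four, and for the cubic threefolds in a countable union of subvarieties of codimension at most three in moduli. Shen \cite{Shen} expressed the condition in these two dimensions in terms of cycles on the square of the Fano variety of lines. In higher dimension, the examples known to us have special equations, such as the almost diagonal cubics of Colliot-Th\'el\`ene \cite{CT}. In the negative direction, there is no decomposition for a very general cubic threefold, by Engel--de Gaay Fortman--Schreieder \cite{EGFS}, or for a very general quartic of any dimension, by B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ}. Over \(\overline\FF_p\) with \(p\) odd, Mboro \cite{Mboro} showed that the Tate conjecture for divisors on surfaces would give a decomposition for every smooth cubic threefold. His argument goes through curves in the intermediate Jacobian and is specific to dimension three.

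We show, unconditionally and in all dimensions, that over finite fields a decomposition of the diagonal is the typical behaviour. Write
\[
b_n=\frac{2^{n+2}+2(-1)^n}{3}
\]
for the primitive middle Betti number of a smooth cubic \(n\)-fold.

\begin{thmAlph}\label{thm:main}
For every \(n\ge3\) there is an integer \(q_0(n)\) with the following property. If \(q\ge q_0(n)\) is an odd prime power, then the proportion of smooth cubic hypersurfaces in \(\PP^{n+1}_{\FF_q}\) that admit a decomposition of the diagonal over \(\FF_q\) is greater than
\[
1-2^{-(b_n-6)/4}.
\]
\end{thmAlph}

In low dimensions, the bounds on the proportion of remaining cubics are as follows.
\begin{center}
\begin{tabular}{cccccc}
\toprule
\(n\)&\(3\)&\(4\)&\(5\)&\(6\)&\(7\)\\
\midrule
\(b_n\)&\(10\)&\(22\)&\(42\)&\(86\)&\(170\)\\
\(2^{-(b_n-6)/4}\)&\(2^{-1}\)&\(2^{-4}\)&\(2^{-9}\)&\(2^{-20}\)&\(2^{-41}\)\\
\bottomrule
\end{tabular}
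\end{center}
In particular, cubics with universally trivial \(\CH_0\) are Zariski dense over \(\overline\FF_p\) for all odd \(p\) and all \(n\ge3\), and they include fourfolds with no primitive algebraic class (Corollary~\ref{cor:consequences}). Theorem~\ref{thm:main} comes from a criterion that applies to an individual cubic over any finite field of odd characteristic.

\begin{thmAlph}\label{thm:criterion}
Let \(X\) be a smooth cubic hypersurface of dimension \(n\ge3\) over \(\FF_q\), with \(q\) odd. Suppose that
\[
\#X(\FF_{q^3})\equiv n\pmod 2,
\]
or that \(X\) has an odd number of closed points of degree \(d\) for some odd \(d\ge5\). Then \(X\) admits a decomposition of the diagonal over \(\FF_q\).
\end{thmAlph}

We do not decide what happens for the cubics that fail this test, in characteristic two, or for very general complex cubics of dimension at least four; see Remark~\ref{rem:limits}. We make no claim about stable rationality.

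Our point of departure is the method of Gounelas \cite{Gounelas}, who studies the second-type lines of a cubic fourfold through a locus of pairs of points in \(X\times X\) whose equations come from the ambient space. We consider instead the pairs collinear with a given point \(z\). They support a cycle of class
\[
\sum_{i=0}^n h^i\times h^{n-i}-\Delta_X-z\times X-X\times z,
\]
where \(h\) is the hyperplane class, and along this cycle the sum of the two points is constant in \(\CH_0\). Intersecting with a correspondence \(\gamma\in\CH_n(X\times X)\) gives the \emph{trace formula}
\[
\gamma_*+\gamma^*=\tau(\gamma)\cdot\mathrm{id}\qquad\text{on }A_0(X_L),
\]
for an explicit integer \(\tau(\gamma)\). Consequently, Frobenius satisfies a quadratic equation on \(A_0(X_L)\), however large the cohomology of \(X\) is. If this group is nonzero, the traces of the powers of Frobenius on primitive cohomology must therefore agree modulo two with those of a \(2\times2\) matrix. A monodromy computation shows that this is rare.

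For \(n=1\), the trace formula is the classical identity between an endomorphism of an elliptic curve, its dual and its trace, which underlies Hasse's theorem. The use of chords to study the diagonal of a cubic is due to Voisin \cite{Voisin} (see also \cite{GS}), and for products of two cycles the formula is a variant of her argument for special cubic fourfolds. To our knowledge, the formula for arbitrary correspondences and its application to Frobenius are new for \(n\ge3\).

\subsection*{Notation}

Chow groups have integer coefficients, and we follow the conventions of \cite{Fulton}. The projections of \(X\times X\) are \(p_1\) and \(p_2\). A class \(\gamma\in\CH_n(X\times X)\) acts on zero-cycles by
\[
\gamma_*\zeta=p_{2*}(\gamma\cdot p_1^*\zeta),\qquad
\gamma^*\zeta=p_{1*}(\gamma\cdot p_2^*\zeta).
\]
A class and its image under a field extension are denoted by the same letter.

\section{Collinear pairs and the trace formula}\label{sec:trace}

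In this section, \(k\) is any field and \(X\subset\PP(V)\) is a smooth cubic of dimension \(n\ge1\), not necessarily with a rational point.

Let \(K/k\) be a field extension. We call \(x,y,z\in X(K)\) \emph{collinear} if there is a line \(\ell\) defined over \(K\) such that either \(X_K\) cuts out the divisor \(x+y+z\) on \(\ell\), or \(\ell\) lies in \(X_K\) and contains the three points. In both cases
\begin{equation}\label{eqn:collinear}
x+y+z=h^n\qquad\text{in }\CH_0(X_K).
\end{equation}
Indeed, the Gysin pullback of \([\ell]\) to \(X_K\) is \(h^n\). It is represented by the intersection divisor in the first case, and by any divisor of \(\OO_\ell(3)\) in the second.

\begin{lem}\label{lem:pairs}
Let \(z\in X(k)\). There are a projective \(k\)-scheme \(B\), a morphism \(\rho\colon B\to X\times X\) and a class \(\beta\in\CH_n(B)\) with the following properties.
\begin{enumerate}
\item If \(K/k\) is a field extension, \(b\in B(K)\) and \(\rho(b)=(x,y)\), then \(x,y,z\) are collinear.
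\item In \(\CH_n(X\times X)\), we have
\[
\rho_*\beta=\sum_{i=0}^n h^i\times h^{n-i}-\Delta_X-z\times X-X\times z.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Let \(\sigma\colon\widetilde X\to X\) be the blow-up of \(z\), with exceptional divisor \(E\), and let
\[
\pi\colon\widetilde X\longrightarrow\PP^n
\]
be the projection to the space of lines through \(z\). The blow-up of \(\PP(V)\) at \(z\) is a \(\PP^1\)-bundle over \(\PP^n\). As \(X\) has multiplicity one at \(z\), the variety \(\widetilde X\) is a divisor of relative degree two in this bundle. The fibre of \(\pi\) over a line \(\ell\) is \(\ell\) itself if \(\ell\subset X\), and is the divisor \(R_\ell=X\cdot\ell-z\) otherwise. Let \(P^\circ\subset\PP^n\) be the open set, possibly empty, on which the discriminant of the corresponding binary quadratic form is nonzero. Over \(P^\circ\), the morphism \(\pi\) is finite and \'etale.

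Put \(Y=\widetilde X\times_{\PP^n}\widetilde X\), and let \(\theta\in\CH_n(Y)\) be the refined Gysin pullback of \([\widetilde X\times\widetilde X]\) along the diagonal of \(\PP^n\). Over \(P^\circ\), the class \(\theta\) is the fundamental class of \(Y\), and the part \(\Delta^\circ\) of \(\Delta_{\widetilde X}\) lying over \(P^\circ\) is an open subscheme of \(Y\). Hence \(\theta-[\Delta_{\widetilde X}]\) restricts to zero on \(\Delta^\circ\). By the localisation sequence, it is the image of a class \(\beta\) on the reduced closed subscheme
\[
B=Y\setminus\Delta^\circ.
\]
We take \(\rho\) to be the restriction of \(\sigma\times\sigma\).

To prove (1), let \(b=(x,y)\in B(K)\) lie over the line \(\ell\). There is nothing to show if \(\ell\subset X_K\). Otherwise \(x\) and \(y\) are rational points of the degree-two divisor \(R_\ell\). If they are distinct, then \(R_\ell=x+y\). If they coincide, then \(\ell\notin P^\circ\) because \(b\notin\Delta^\circ\), and so \(R_\ell=2x\).

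To prove (2), put \(\xi=c_1(\pi^*\OO(1))=\sigma^*h-E\). The formula for the diagonal of \(\PP^n\) shows that the image of \(\theta\) in \(\CH_n(\widetilde X\times\widetilde X)\) is \(\sum_i\xi^i\times\xi^{n-i}\). Since \(\sigma^*h\cdot E=0\), and \(E\simeq\PP^{n-1}\) has normal bundle \(\OO(-1)\) and is contracted to \(z\), we have
\[
\sigma_*\xi^i=h^i\quad(0\le i<n),\qquad \sigma_*\xi^n=h^n-z.
\]
Pushing \(\theta-[\Delta_{\widetilde X}]\) forward to \(X\times X\) gives the stated class.
\end{proof}

For \(\gamma\in\CH_n(X\times X)\), define integers \(d_1,d_2\) by \(p_{i*}\gamma=d_i[X]\). Thus \(\gamma_*\) and \(\gamma^*\) multiply degrees by \(d_1\) and \(d_2\), respectively. Set
\begin{equation}\label{eqn:tau}
\tau(\gamma)=\sum_{i=0}^n\deg\bigl(\gamma\cdot(h^i\times h^{n-i})\bigr)
-\deg(\gamma\cdot\Delta_X)-2d_1-2d_2.
\end{equation}

\begin{prop}[Trace formula]\label{prop:trace}
For every \(\gamma\in\CH_n(X\times X)\), every field extension \(L/k\) and every \(\zeta\in A_0(X_L)\), we have
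\[
\gamma_*\zeta+\gamma^*\zeta=\tau(\gamma)\,\zeta.
\]
\end{prop}
\begin{proof}
Write \(s=p_{1*}+p_{2*}\colon\CH_0(X\times X)\to\CH_0(X)\), and put
\[
c=\gamma\cdot\Bigl(\sum_{i=0}^n h^i\times h^{n-i}-\Delta_X\Bigr),
\qquad
c'=s(c)-(\deg c-d_1-d_2)\,h^n.
\]
The formation of these classes commutes with field extension, and \(\tau(\gamma)=\deg c-2d_1-2d_2\).

We first treat a rational point \(z\in X(k)\). Take \(B,\rho,\beta\) from Lemma~\ref{lem:pairs}, and let \(b\) be a closed point of \(B\) with residue field \(K\). Apply \eqref{eqn:collinear} to the associated \(K\)-point and push forward along \(X_K\to X\). This gives
\[
s(\rho_*[b])=[K:k]\,(h^n-z).
\]
It follows that
\begin{equation}\label{eqn:constant-sum}
s(w)=\deg(w)\,(h^n-z)\qquad\text{for all }w\in\rho_*\CH_0(B).
\end{equation}
Since \(X\times X\) is smooth, the projection formula \cite[Proposition~8.1.1]{Fulton} shows that \(w=\gamma\cdot\rho_*\beta\) belongs to \(\rho_*\CH_0(B)\). By Lemma~\ref{lem:pairs},
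\[
w=c-z\times\gamma_*z-\gamma^*z\times z.
\]
Substitution in \eqref{eqn:constant-sum} yields
\[
s(c)-(d_1+d_2)z-\gamma_*z-\gamma^*z=(\deg c-d_1-d_2)(h^n-z),
\]
which rearranges to
\begin{equation}\label{eqn:point}
\gamma_*z+\gamma^*z=\tau(\gamma)\,z+c'.
\end{equation}

Now let \(z\) be a closed point of \(X_L\), with residue field \(K\). We apply \eqref{eqn:point} to the associated rational point of \(X_K\). The operators \(\gamma_*\) and \(\gamma^*\) commute with pushforward along the finite morphism \(X_K\to X_L\), so
\[
\gamma_*z+\gamma^*z=\tau(\gamma)\,z+[K:L]\,c'\qquad\text{in }\CH_0(X_L).
\]
By linearity, \(\gamma_*\zeta+\gamma^*\zeta=\tau(\gamma)\zeta+\deg(\zeta)c'\) for every zero-cycle \(\zeta\) on \(X_L\). The last term vanishes on \(A_0(X_L)\).
\end{proof}

The next statement is well known for cubics containing a line, where it follows from a unirational parametrisation of degree two. It is also a first instance of the trace formula.

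\begin{lem}\label{lem:two-torsion}
If \(k\) is finite and \(n\ge3\), then \(2A_0(X_L)=0\) for every field extension \(L/k\).
\end{lem}
\begin{proof}
The Fano variety of lines of \(X\) is nonempty, smooth and geometrically connected \cite{AK}. By the Lang--Weil estimates, it has a point over the extension of \(k\) of degree \(r\) for every sufficiently large \(r\). Pushing forward the corresponding line gives a one-cycle of degree \(r\) on \(X\). Taking the difference for two consecutive values of \(r\), we obtain \(C\in\CH_1(X)\) with \(\deg(C\cdot h)=1\).

Let \(\gamma=C\times h\). Both factors have positive codimension, so \(\gamma_*\) and \(\gamma^*\) vanish on zero-cycles and \(d_1=d_2=0\). Only the term \(i=1\) contributes to the sum in \eqref{eqn:tau}, and \(\tau(\gamma)=3-1=2\). We conclude by Proposition~\ref{prop:trace}.
\end{proof}

\section{Frobenius and the exceptional cubics}\label{sec:frobenius}

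From now on, \(n\ge3\) and \(q\) is odd. For a smooth cubic \(n\)-fold \(X\) over \(\FF_q\) and \(r\ge1\), put
\[
a_r=\#X(\FF_{q^r})+n+1\ \bmod 2\ \in\FF_2.
\]
We call a sequence \((a_r)_{r\ge1}\) in \(\FF_2\) \emph{exceptional} if it is one of the two periodic sequences
\begin{equation}\label{eqn:exceptional}
0,0,0,0,0,0,\ldots\qquad\text{and}\qquad1,1,0,1,1,0,\ldots,
\end{equation}
and we call \(X\) exceptional if its sequence is.

\begin{prop}\label{prop:frobenius}
If \(X\) is not exceptional, then it admits a decomposition of the diagonal over \(\FF_q\).
\end{prop}
\begin{proof}
The Chevalley--Warning theorem provides a rational point. We assume that \(A=A_0(X_L)\) is nonzero for some \(L/\FF_q\), and show that \(X\) is exceptional. By Lemma~\ref{lem:two-torsion}, \(A\) is an \(\FF_2\)-vector space.

Let \(\Fr\colon X\to X\) be the \(\FF_q\)-morphism raising the coordinates to the \(q\)-th power. Its base change to \(L\) is a finite flat \(L\)-morphism of degree \(q^n\). Let \(\Phi\) and \(\Psi\) be the endomorphisms of \(A\) given by pushforward and pullback along this morphism. Then
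\[
\Phi\Psi=q^n=1.
\]
The graph \(\gamma_r\) of \(\Fr^r\) meets the diagonal transversally in \(\#X(\FF_{q^r})\) geometric points, and \((\Fr^r)^*h=q^rh\). Therefore
\[
\tau(\gamma_r)=3\sum_{i=0}^nq^{ri}-\#X(\FF_{q^r})-2-2q^{rn},
\]
which reduces to \(a_r\) modulo two. Proposition~\ref{prop:trace} gives
\[
\Phi^r+\Psi^r=a_r\cdot\mathrm{id}_A\qquad(r\ge1).
\]
This also holds for \(r=0\) if we set \(a_0=0\). The case \(r=1\) shows that \(\Phi\) and \(\Psi\) commute, and hence
\[
(\Phi+\Psi)(\Phi^r+\Psi^r)=(\Phi^{r+1}+\Psi^{r+1})+(\Phi^{r-1}+\Psi^{r-1}).
\]
As \(A\ne0\), we obtain the recursion
\[
a_{r+1}=a_1a_r+a_{r-1}\qquad(r\ge1)
\]
in \(\FF_2\). Its solutions with \(a_1=0\) and \(a_1=1\) are the two sequences \eqref{eqn:exceptional}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let \(N_d\) be the number of closed points of degree \(d\) on \(X\). Then
\[
a_r\equiv n+1+\sum_{d\mid r,\ d\text{ odd}}N_d\pmod2.
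\]
Suppose that \(X\) is exceptional. Then \(a_3=0\), so \(\#X(\FF_{q^3})\equiv n+1\pmod 2\). Moreover, \(a_r=a_1\) if \(3\nmid r\), and \(a_r=a_3\) if \(3\mid r\). In either case, the sum of the \(N_d\) over the odd divisors \(d\ge5\) of \(r\) is even. By induction, \(N_d\) is even for every odd \(d\ge5\). Thus a cubic satisfying either hypothesis of the theorem is not exceptional, and Proposition~\ref{prop:frobenius} applies.
\end{proof}

We turn to counting the exceptional cubics. Let \(U\) be the scheme over \(\ZZ[1/2]\) parametrising smooth cubics in \(\PP^{n+1}\). It is open in a projective space. Primitive middle cohomology with coefficients in \(\FF_2\) defines a local system on \(U\), with a nondegenerate pairing given by cup product. Let \(W\) be its fibre at a complex point. Then
\[
\dim W=b_n=2m,\qquad m=\frac{2^{n+1}+(-1)^n}{3},
\]
and \(m\) is odd and at least five.

The \(2\)-adic cohomology of a smooth cubic in characteristic different from two is torsion free. Since \(3\) is a unit in \(\ZZ_2\), it is the direct sum of the primitive middle cohomology and the span of the powers of \(h\). The Grothendieck--Lefschetz formula therefore gives
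\begin{equation}\label{eqn:lefschetz}
a_r=\tr(g_X^r),
\end{equation}
where \(g_X\) is the geometric Frobenius element of the point \(X\in U(\FF_q)\), acting on \(W\) and defined up to conjugacy. The monodromy of \(W\) can be read off from the results of Beauville over \(\CC\).

\begin{lem}\label{lem:monodromy}
There is a quadratic form \(Q\) on \(W\), whose polar form is the cup product, such that \(\pi_1(U)\) has image \(\Gamma=\Or(W,Q)\). If \(\widetilde U\to U\) is the corresponding \(\Gamma\)-cover, then every geometric fibre of \(\widetilde U\) over \(\ZZ[1/2]\) is connected.
\end{lem}
\begin{proof}
We begin over \(\CC\). Let \(\Lambda\) be the integral primitive cohomology, so that \(W=\Lambda/2\Lambda\). For odd \(n\), the monodromy group is the stabiliser in \(\Sp(\Lambda)\) of a quadratic refinement \(Q\) of the pairing on \(W\) \cite[Th\'eor\`eme~4]{Beauville}. Since \(\Sp(\Lambda)\to\Sp(W)\) is surjective, its image is \(\Or(W,Q)\).

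For even \(n\), the lattice \(\Lambda\) is even and has a hyperbolic plane \(\ZZ e\oplus\ZZ f\) as an orthogonal summand \cite[Section~1.1]{Huybrechts}, where \(e^2=f^2=0\) and \((e,f)=1\). Put \(Q(v)=v^2/2\bmod2\) and \(\epsilon=(-1)^{n/2}\). By \cite[Th\'eor\`eme~2]{Beauville} (see also \cite[Section~1.2]{Huybrechts}), the monodromy group consists of all isometries of the middle cohomology that fix \(h^{n/2}\) and have trivial real spinor norm. Here the spinor norm is normalised to be trivial on reflections in vectors of square \(2\epsilon\). In particular, the group contains the reflection in every \(v\in\Lambda\) with \(v^2=2\epsilon\).

The group \(\Or(W,Q)\) is generated by the transvections \(t_v(x)=x+(x,v)v\) with \(Q(v)=1\), because \(\dim W>4\) \cite[Chapter~11]{Taylor}. If \(Q(v)=1\) and \((v,e)=1\), then \(v\) has a lift of square \(2\epsilon\) of the form
\[
f+(\epsilon-w^2/2)\,e+w,\qquad w\perp e,f,
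\]
so \(t_v\) comes from monodromy. If \(Q(v)=1\) and \((v,e)=0\), choose \(u\in W\) with \((u,e)=(u,v)=1\). Replacing \(u\) by \(u+e\) if necessary, we may assume that \(Q(u)=1\). The previous case applies to \(u\) and \(u+v\), and \(t_v=t_ut_{u+v}t_u\). Thus the complex monodromy group on \(W\) is \(\Gamma\) for every \(n\).

The image of \(\pi_1(U)\) equals that of \(\pi_1(U_\QQ)\), so it preserves the pairing and normalises \(\Gamma\). Two quadratic refinements of the pairing differ by a linear form, and \(\Gamma\) fixes no nonzero linear form. Hence \(Q\) is the only \(\Gamma\)-invariant refinement. It is therefore preserved by \(\pi_1(U)\), whose image is consequently \(\Gamma\).

Finally, fix an odd prime \(p\), and let \(R\) be the ring of Witt vectors of \(\overline\FF_p\). There is a Lefschetz pencil of cubics over \(\overline\FF_p\) by \cite[Expos\'e~XVII, Th\'eor\`eme~2.5]{SGA7}. Its lifts to \(R\) are Zariski dense among pencils in characteristic zero. By Bertini's theorem, we can choose a lift \(D\simeq\PP^1_R\) over which \(\widetilde U\) has connected geometric generic fibre.

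The total space of the lifted pencil is smooth over \(R\). The critical scheme of its projection to \(D\) is proper over \(R\) and is locally defined by \(n+1\) partial derivatives. Their Jacobian is the Hessian, which is invertible at an ordinary double point because \(p\ne2\). Thus the critical scheme is a disjoint union of sections over \(R\). Their images in \(D\) are disjoint, as they are so on the closed fibre. It follows that \(D\cap U_R\) is the complement of a finite \'etale divisor in \(\PP^1_R\). Since \(R\) has generic characteristic zero, the cover is tame along this divisor. The tame specialisation theorem (\cite[Expos\'e~XIII, Section~2]{SGA1}, \cite[Section~8.17]{Katz}) says that its monodromy groups on the geometric generic and special fibres then agree. Hence \(\pi_1(U_{\overline\FF_p})\) surjects onto \(\Gamma\).
\end{proof}

Call \(g\in\Gamma\) exceptional if the sequence \((\tr(g^r))_{r\ge1}\) is exceptional, and let \(\varepsilon_n\) be the proportion of such elements in \(\Gamma\).

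\begin{lem}\label{lem:count}
We have \(\varepsilon_n<2^{-(m-3)/2}=2^{-(b_n-6)/4}\).
\end{lem}
\begin{proof}
We first list the possible characteristic polynomials. The characteristic polynomial of \(g\in\Gamma\) is self-reciprocal, so it can be written uniquely as
\[
P(x)=x^m\,\Pi(x+x^{-1}),\qquad\Pi\in\FF_2[y]\text{ monic of degree }m.
\]
The factor \(y\) of \(\Pi\) corresponds to \((x+1)^2\). For an irreducible polynomial \(\pi\ne y\) of degree \(d\), the polynomial \(x^d\pi(x+x^{-1})\) is separable. We call \(\pi\) \emph{inert} if this polynomial is irreducible, and \emph{split} if it is a product of two distinct, mutually reciprocal irreducible polynomials of degree \(d\). For example, \(y+1\) is inert and corresponds to \(x^2+x+1\). There are no split polynomials of degree one or two, and at most \(2^d/(2d)\) of degree \(d\).

The series \(\sum_{r\ge1}\tr(g^r)x^r\) equals \(xP'(x)/P(x)\), so it vanishes exactly when \(P\) is a square. The second sequence in \eqref{eqn:exceptional} consists of the power sums of the roots of \(x^2+x+1\). Thus \(g\) is exceptional exactly when \(P\) or \((x^2+x+1)P\) is a square, that is, when every irreducible factor of \(\Pi\) other than \(y\) and \(y+1\) has even multiplicity. As \(m\) is odd, this means that
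\begin{equation}\label{eqn:two-families}
\Pi=y\,\Theta^2\qquad\text{or}\qquad\Pi=(y+1)\,\Theta^2,
\end{equation}
with \(\Theta\) monic of degree \((m-1)/2\).

We next bound the proportion \(\mu(\Pi)\) of elements with a given polynomial \(\Pi=y^a\prod_{\pi\ne y}\pi^{e_\pi}\). Write \(g=su\), where \(s\) has odd order and \(u\) is a unipotent element commuting with \(s\). By the classification of semisimple isometries \cite{Wall}, the exponents \(e_\pi\) determine the quadratic space \((W^s)^\perp\) together with the action of \(s\). Witt cancellation then determines the quadratic space \(W^s\). Hence \(\Pi\) arises from at most one conjugacy class of elements \(s\), and the centraliser is
\[
C_\Gamma(s)\simeq\Or^{\pm}_{2a}(2)\times
\prod_{\pi\text{ inert}}\GU_{e_\pi}(2^{\deg\pi})\times
\prod_{\pi\text{ split}}\GL_{e_\pi}(2^{\deg\pi}).
\]
So \(\mu(\Pi)\) is either zero or the proportion of unipotent elements in this group.

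The groups \(\GU_e(t)\) and \(\GL_e(t)\) each contain \(t^{e(e-1)}\) unipotent elements \cite[Theorem~15.1]{Steinberg}. For \(e\ge1\), the corresponding proportions are
\begin{align*}
t^{-e}\prod_{i=1}^e\bigl(1-(-t)^{-i}\bigr)^{-1}&\le t^{-e}
&&\text{for }\GU_e(t),\\
t^{-e}\prod_{i=1}^e\bigl(1-t^{-i}\bigr)^{-1}&\le t^{-e}\Bigl(1+\frac1{t-2}\Bigr)
&&\text{for }\GL_e(t),\ t>2.
\end{align*}
The first inequality follows by grouping consecutive factors in pairs. For \(t=2\), the same grouping gives the better bound \(\frac89\,2^{-e}\).

For \(a\ge1\), the group \(\Or^\pm_{2a}(2)\) contains \(2^{2a^2-2a+1}(\frac32\mp2^{-a})\) unipotent elements; see \cite{FST}. Their proportion is \(2^{-a}w_a^\pm\), where
\[
w_a^\pm=\frac{\frac32\mp2^{-a}}{1\mp2^{-a}}\ \prod_{i=1}^{a-1}(1-4^{-i})^{-1}.
\]
We claim that \(w_a^\pm\le\frac94\). The product is at most \(\frac{16}{11}\), and the fraction preceding it is at most \(\frac{23}{15}\) if the type is minus or \(a\ge4\). The remaining values \(w_1^+,w_2^+,w_3^+\) are \(2,\frac{20}9,\frac{704}{315}\), which proves the claim.

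Put
\[
\lambda(\Theta)=\prod_{\pi\mid\Theta,\ \pi\text{ split}}\Bigl(1+\frac1{2^{\deg\pi}-2}\Bigr),
\]
and let \(\delta(\Theta)\) be \(1\) if \(y\mid\Theta\) and \(0\) otherwise. Multiplying the preceding bounds gives
\begin{align*}
2^m\mu(y\,\Theta^2)&\le\tfrac94\,\lambda(\Theta),\\
2^m\mu\bigl((y+1)\,\Theta^2\bigr)&\le\bigl(\tfrac89+\tfrac{10}9\,\delta(\Theta)\bigr)\lambda(\Theta).
\end{align*}
In the second line, the factor \(y+1\) contributes \(\frac89\), and an orthogonal factor is present only if \(\delta(\Theta)=1\).

It remains to average over \(\Theta\). A fixed monic polynomial of degree \(d\) divides a proportion at most \(2^{-d}\) of the polynomials \(\Theta\). Expanding the product defining \(\lambda\), we see that the averages of \(\lambda\) and \(\delta\lambda\) are at most \(M\) and \(M/2\), respectively, where
\[
M=\prod_{\pi\text{ split}}\Bigl(1+\frac{2^{-\deg\pi}}{2^{\deg\pi}-2}\Bigr)
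\le\exp\Bigl(\sum_{d\ge3}\frac1{2d(2^d-2)}\Bigr)
\le e^{1/18}<\frac{18}{17}.
\]
Here we used \(2d(2^d-2)\ge36\cdot2^{d-3}\). Summing over the two families \eqref{eqn:two-families}, we find
\[
\varepsilon_n\le2^{-m}\,2^{(m-1)/2}\cdot\frac{18}{17}\Bigl(\frac94+\frac89+\frac59\Bigr)
=\frac{133}{34}\,2^{-(m+1)/2}<2^{-(m-3)/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:monodromy}, the arithmetic and geometric monodromy groups of \(\widetilde U\to U\) are equal to \(\Gamma\) in every odd characteristic. The uniform Chebotarev theorem \cite[Theorem~9.7.13]{KatzSarnak} therefore gives a constant \(C_n\) such that, for all sufficiently large odd \(q\) and every conjugation-invariant subset \(S\subset\Gamma\),
\begin{equation}\label{eqn:chebotarev}
\left|\frac{\#\{X\in U(\FF_q)\mid g_X\in S\}}{\#U(\FF_q)}-\frac{\#S}{\#\Gamma}\right|\le C_n\,q^{-1/2}.
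\end{equation}
Take \(S\) to be the set of exceptional elements. By \eqref{eqn:lefschetz}, the proportion of exceptional cubics is at most \(\varepsilon_n+C_nq^{-1/2}\). The inequality in Lemma~\ref{lem:count} is strict, so this is less than \(2^{-(b_n-6)/4}\) once \(q\) is large in terms of \(n\). Every other smooth cubic admits a decomposition of the diagonal by Proposition~\ref{prop:frobenius}.
\end{proof}

We close with three consequences. The last shows that the fourfolds obtained here need not be special.

\begin{cor}\label{cor:consequences}
Let \(n\ge3\).
\begin{enumerate}
\item For every odd prime \(p\), the smooth cubic \(n\)-folds over \(\overline\FF_p\) admitting a decomposition of the diagonal are Zariski dense in the space of all cubics.
\item Let \(X\) be a smooth cubic \(n\)-fold over \(\QQ\) outside a certain thin subset of \(U(\QQ)\). Then the reduction of \(X\) modulo \(p\) admits a decomposition of the diagonal for all \(p\) in a set of primes of density \(1-\varepsilon_n\).
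\item There is a constant \(c>0\) such that, for all sufficiently large odd \(q\), a proportion at least \(c\) of the smooth cubic fourfolds over \(\FF_q\) admit a decomposition of the diagonal and have no nonzero primitive algebraic class in \(H^4(X_{\overline\FF_q},\QQ_2(2))\).
\end{enumerate}
\end{cor}
\begin{proof}
A proper closed subset of \(U_{\overline\FF_p}\) contains a proportion \(O(q^{-1})\) of \(U(\FF_q)\) as \(q\) runs through the powers of \(p\). Thus (1) follows from Theorem~\ref{thm:main}.

For (2), Hilbert's irreducibility theorem applied to \(\widetilde U_\QQ\to U_\QQ\) shows that, outside a thin set, the absolute Galois group of \(\QQ\) acts on the primitive \(\FF_2\)-cohomology of \(X\) with image \(\Gamma\). By the Chebotarev density theorem, the primes of good reduction at which \(X\) is not exceptional have density \(1-\varepsilon_n\).

For (3), recall that the primitive lattice of a cubic fourfold is the sum of \(A_2\), two copies of \(E_8\) and two hyperbolic planes. Hence \(\Gamma=\Or_{22}^-(2)\). This group contains the cyclic group \(\GU_1(2^{11})\), a generator of which has irreducible characteristic polynomial. By \eqref{eqn:chebotarev}, the characteristic polynomial of \(g_X\) is irreducible for a proportion of cubics that is bounded away from zero. Such cubics are not exceptional.

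For one of them, the characteristic polynomial of Frobenius on the primitive part of \(H^4(X_{\overline\FF_q},\QQ_2(2))\) has coefficients in \(\ZZ[1/q]\). It is irreducible modulo two, hence over \(\QQ\). If there were a nonzero primitive algebraic class, one of its roots would be a root of unity, and it would be the cyclotomic polynomial of index \(23\) or \(46\). Both are reducible modulo two, because \(2\) has order \(11\) modulo \(23\). This is a contradiction.
\end{proof}

\begin{rem}\label{rem:limits}
One would like to apply the trace formula to the remaining cubics, but the argument stops in each case. The sequences \eqref{eqn:exceptional} are those given by the traces of Frobenius on elliptic curves. They are compatible with the recursion in Proposition~\ref{prop:frobenius}, so the exceptional cubics require further input. For even \(q\), all the integers \(\tau(\gamma_r)\) are even by the Chevalley--Warning theorem, and the relations obtained are satisfied by \(\Phi=\Psi=0\).

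Over \(\CC\), the K\"unneth decomposition of the diagonal shows that \(\tau(\gamma)\) is congruent modulo two to the trace of the component of \(\gamma\) acting on primitive \(2\)-adic cohomology. For a very general cubic this component is a scalar and \(b_n\) is even, so every \(\tau(\gamma)\) is even. This is consistent with the theorem of \cite{EGFS} for threefolds. What finite fields supply is a correspondence that is usually far from scalar.
\end{rem}

\end{document}
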